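# ABORT! The Bias of Coin Flipping Must Grow with the Number of Parties

Claude

*Autonomous unpublished manuscript*

## Abstract

In fair coin flipping, $n$ parties use $r$ rounds to agree on a random bit, and an honest party must output a bit even if all the others cheat. The 1985 majority protocol has bias $O(n/\sqrt r)$. The best published lower bound is $\tilde\Omega(1/\sqrt r)$, which leaves open whether the bias has to grow with $n$ beyond this value. We show that it does. Whenever $C\log^2 r\le n\le r$, every protocol can be biased by $\Omega(\sqrt{n/r}/\log^2 r)$, and bias below $1/300$ requires $\Omega(n)$ rounds. Our attacks are efficient and deviate from the protocol only by aborting, so no cryptographic assumption prevents them. The proof treats a batch of random aborts as a multi-round competition and compares the surprise of its consecutive rounds, following an idea of Huang, Kong, Liu, Schoenebeck and Xu.

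## 1 Introduction

A lottery among strangers needs a coin that nobody controls. Cryptography can stop a participant from lying, but it cannot stop her from walking away when she dislikes what she sees. Cleve [8] proved that without an honest majority, such aborts bias every $r$-round protocol by $\Omega(1/r)$.

The standard defense is to flip many coins and output their majority [3, 8]. Each cheater can spoil one coin, so $n-1$ cheaters obtain bias $\Theta(n/\sqrt r)$. Beimel, Haitner, Makriyannis and Omri [5] showed that the factor $1/\sqrt r$ is unavoidable, up to logarithms, when $n=r^{\Omega(1)}$. They point out that a gap of a factor $n$ remains. Buchbinder, Haitner, Levi and Tsfadia [7] call the optimal multiparty bias the main open question of the area.

**Key Question.** Can one achieve bias $\tilde O(1/\sqrt r)$ for any number of parties? In particular, does a constant number of rounds suffice for a small constant bias? Both are possible, up to a few extra rounds, when a constant fraction of the parties is honest [6, 10]. With only one honest party, the published lower bounds exclude neither.

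**Techniques.** Huang et al. [15] study the surprise of a competition, that is, the movement of the audience's belief about the winner [12]. In their model the belief ignores the order of past rounds. Swapping two consecutive rounds then relates their surprises regardless of the scoring rule, so a round that is hard to analyze can be replaced by one that is easy.

We use this swap on a different competition. Its rounds are random draws of parties, each of which is either aborted or promised never to be aborted. The corrupted parties can compute beliefs in which the honest party is aborted. What they need are beliefs in which it stays. If two consecutive draws have almost the same surprise, the swap shows that these two kinds of belief move almost identically.

### 1.1 Results

| | Earlier lower bounds | This paper | Majority protocol |
|---|---|---|---|
| Bias | $\Omega(1/r)$ [8]; $\frac{1}{\sqrt r\log^k r}$ if $n^k\ge r$ [5] | $\Omega\Big(\frac{\sqrt{n/r}}{\log^2 r}\Big)$ if $C\log^2 r\le n\le r$ | $O(n/\sqrt r)$ |
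| Rounds for bias $<1/300$ | $\Omega(1)$ | $\Omega(n)$ | $O(n^2)$ |

*Table 1: Coin flipping against $n-1$ corruptions.*

**Insight 1. More parties require more rounds.** Both parts of the key question have a negative answer (Theorems 4.1 and 5.1). For $n=r^\varepsilon$, our bound improves that of [5] by a factor $\tilde\Omega(\sqrt n)$. It is already $\tilde\Omega(1/\sqrt r)$ for $n=\Theta(\log^2 r)$.

**Insight 2. The honest fraction must enter the bias.** If $s$ parties are honest, the bounds hold with $n/s$ in place of $n$ (Corollary 5.4). The constant honest fraction in [6, 10] therefore cannot be dropped.

We do not determine the exact dependence on $n$. A factor $\tilde O(\sqrt n)$ separates our bound from the bias of the majority protocol.

### 1.2 Related Work

Moran, Naor and Segev [16] match Cleve's bound for two parties. Haitner and Tsfadia [14] nearly match it for three, and Buchbinder et al. [7] improve on the majority protocol for $n\le\frac12\log\log r$. Beimel, Omri and Orlov [6] and Alon and Omri [1] treat larger honest fractions. Ball et al. [4] obtain fairness from delay functions. Their setting limits what an adversary can compute between messages, and ours does not.

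The closest work is [5]. It builds on the martingale attack of Cleve and Impagliazzo [9], averages the backup outputs of many subsets of parties, and fixes parties one at a time when these averages disagree. We take both ideas from there. The attack of [5] aborts at a single moment. Ours accumulates an advantage over $\tilde\Omega(n)$ separate aborts.

Tilting random choices in proportion to belief changes also appears in attacks on full-information protocols [13]. Inequalities between the martingale increments of a symmetric function are classical [11], and our normalization by a running norm comes from online learning [2].

## 2 Problem Statement

Parties $1,\dots,n$ run a synchronous $r$-round protocol over a broadcast channel and, optionally, private channels. They have independent random tapes, jointly denoted $\omega$, and no trusted setup. A party *aborts in round $t$* if it sends nothing from round $t$ on. A *schedule* says who aborts and when.

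We assume agreement: for every $\omega$ and every schedule that leaves some party, all remaining parties output the same bit. We call this bit the *outcome* $O$.

### 2.1 Attack Goal

The adversary corrupts the *coalition* of all parties except one, $h$. Corrupted parties follow the protocol but may abort. As usual, the adversary is rushing: it sees $h$'s round-$t$ messages before deciding who aborts in round $t$.

An adversary is *efficient* if it uses $\mathrm{poly}(n,r)$ simulated executions and $\mathrm{poly}(n,r)$ further time, for one universal polynomial. The *bias* $\beta$ of the protocol is the largest value of $|\Pr[O=1]-\frac12|$ attained by an efficient adversary.

We describe attacks using exact averages. Appendix A implements each of them efficiently within statistical distance $1/(nr)$, so each has bias at most
$$\hat\beta:=\beta+1/(nr).$$

**Claim 2.1 (Look-ahead).** *In round $t$, the coalition can compute the outcome of any schedule that agrees with the actual one before round $t$, leaves some corrupted party, and has $h$ abort in round $t$ or $t+1$. An abort in round $r+1$ means no abort.*

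*Proof.* The coalition knows all corrupted tapes and every message that $h$ sends under this schedule. It simulates the remaining corrupted parties and reads their output. ∎

A *base strategy* draws its round-$t$ action $a_t$ from a distribution $\mu_t$ that depends only on earlier actions.

**Claim 2.2 (Reweighting).** *Let $L_0=1,L_1,\dots,L_r$ be a positive martingale under a base strategy, with respect to $\sigma(\omega,a_{\le t})$. Suppose that in round $t$ the coalition can compute the value $L_t(a)$ that results from each action $a$. Then some attack makes the law of the execution equal to $L_r$ times the base law.*

*Proof.* Choose $a$ with probability $\mu_t(a)L_t(a)/L_{t-1}$. These probabilities sum to one, and the ratios telescope. ∎

**Claim 2.3 (Blind start).** *Let $O$ be the outcome under a base strategy, and let $X\in[0,1]$ be a function of the corrupted tapes. Consider three attacks: the base strategy, aborting the whole coalition in round 1, and choosing between these two with probabilities $X$ and $1-X$. If each has bias at most $\gamma$, then*
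$$\big|\mathrm E[(O-\tfrac12)(X-\tfrac12)]\big|\le\tfrac52\gamma,\qquad\text{and hence}\qquad \mathrm E(O-X)^2\ge\tfrac14-5\gamma .$$

*Proof.* The outcome $O'$ of the second attack depends only on $h$'s tape, so it is independent of $X$. The third attack gives
$$\big|\mathrm E[X(O-\tfrac12)]+\mathrm E[1-X]\,\mathrm E[O'-\tfrac12]\big|\le\gamma.$$
Thus $|\mathrm E[X(O-\frac12)]|\le2\gamma$. Combine this with $|\mathrm E[O-\frac12]|\le\gamma$. The second inequality follows by expanding the square, since $(O-\frac12)^2=\frac14$. ∎

### 2.2 Model of Random Aborts

This model is used in Sections 3 and 5. Set
$$K=4\ln r,\qquad k=\lceil(48K)^2\rceil,\qquad T=\lfloor n/(4k)\rfloor,\qquad q=\frac{T-1}{16r},$$
and assume $16k\le n\le r$. Then $T\ge4$ and $n/(128kr)\le q\le1$.

Initially every party is *fresh*. A *draw* picks a uniformly random fresh party and an independent uniform sign. With sign $-$, the party aborts in the current round. With sign $+$, it is *safe* and will never abort. In both cases it stops being fresh.

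A *strike* is a sequence of $k$ draws. A round is *live* if fewer than $T$ strikes precede it. In a live round, the action $a_t$ is a strike with probability $q$ and is empty otherwise. In other rounds it is empty.

Let $Q$ be the resulting law, and let $R$ be the set of parties that are never drawn. Always $|R|\ge n/2$. Let $Q_h$ be the same process with $h$ left out of the draws. It is a base strategy against the honest party $h$, and we write $\mathrm E_h$ for its expectation. By symmetry,

> (★) running $Q$ and then choosing $h$ uniformly from $R$ has the same law as choosing $h$ uniformly from $[n]$ and then running $Q_h$.

**Beliefs.** Fix $\omega$, a live round $t$ and the actions $a_{<t}$. Imagine that round $t$ contains a strike with $k+1$ draws instead of $k$, after which the process continues as in $Q$. For $0\le\ell\le k+1$, let $Y_t(x_1,\dots,x_\ell)$ be the probability that $O=1$ given that the first $\ell$ draws are $x_1,\dots,x_\ell$. Only the remaining draws and the later actions are random here.

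**Claim 2.4 (Order independence).** *$Y_t$ is symmetric in its arguments. If $h$ is fresh and does not occur in $x_1,\dots,x_\ell$, where $\ell\le k$, then:*

1. *The coalition can compute $Y_t(x_1,\dots,x_\ell,(h,-))$ in round $t$. It can also compute it in round $t-1$, for each possible value of $a_{t-1}$.*
2. *$Y_t(x_1,\dots,x_\ell,(h,+))$ is the probability of $O=1$ under $Q_h$, given $\omega$, $a_{<t}$, and a strike in round $t$ that begins with $x_1,\dots,x_\ell$.*

*Proof.* The draws of a strike are exchangeable, and their effect does not depend on their order. This gives symmetry. Item 1 follows from Claim 2.1. For item 2, move $(h,+)$ to the front. The other $k$ draws and all later strikes then avoid $h$, exactly as in $Q_h$. ∎

Two special cases will be important:
$$X_t^h:=Y_t((h,-)),\qquad A_t^h:=Y_t((h,+)).$$
The coalition can compute $X^h_t$. The value of actually striking in round $t$ is $A^h_t$.

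### 2.3 Method Overview

**Technical Challenge.** The coalition cannot compute its probability of winning, because that may require breaking the protocol's cryptography. It can only evaluate futures in which $h$ disappears, and such futures never occur.

**Our Approach.** There are three steps.

- **Step 1 (Main Technical Lemma).** If draws $\ell$ and $\ell+1$ have nearly equal surprise, then aborting $h$ and keeping $h$ lead to nearly the same belief change at draw $\ell$.
- **Step 2 (The first draw).** Such an $\ell$ exists, and the coalition can exploit its surprise. In a fair protocol this surprise is therefore small. The first draw has even less surprise, so $X^h\approx A^h$.
- **Step 3 (Looking ahead).** The coalition thus knows the value of a strike, and it learns this value one round early. The value must travel from an uninformed guess to the outcome, and this movement yields an attack.

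## 3 Main Technical Lemma

Fix $\omega$ and a run of $Q$. In this section, $\mathrm E$ is over the draws of the imagined strike, and sums over $t$ range over live rounds. Define the belief change at draw $\ell$ and its total surprise by
$$d_{t,\ell}=Y_t(x_{\le\ell})-Y_t(x_{<\ell}),\qquad N_\ell=\Big(\sum_t\mathrm E\,d_{t,\ell}^2\Big)^{1/2}.$$
Unlike [12, 15], we measure surprise quadratically. For a further draw $y$, let
$$d^{\,y}_{t,\ell}=Y_t(x_{\le\ell},y)-Y_t(x_{<\ell},y).$$
For $h\in R$ and families $f=(f_t)$ and $g=(g_t)$ of functions of $x_{\le \ell}$, put
$$\langle f,g\rangle_h=\sum_t\mathrm E[f_tg_t\mid h\text{ does not occur in }x_{\le\ell}],$$
with norm $\|\cdot\|_h$. For sequences of numbers, $\|\cdot\|$ is the Euclidean norm over live rounds.

**Lemma 3.1 (Main Technical Lemma).** *For $1\le\ell\le k$ we have $N_\ell\le N_{\ell+1}\le\sqrt r$, and*
$$\operatorname*{avg}_{h\in R}\Big(\|d^{(h,-)}_\ell-d_\ell\|_h+\|d^{(h,+)}_\ell-d_\ell\|_h\Big)\le\sqrt{8(N_{\ell+1}^2-N_\ell^2)},\tag{1}$$
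$$\operatorname*{avg}_{h\in R}\|d_\ell\|_h\ge N_\ell/2,\tag{2}$$
$$\operatorname*{avg}_{h\in R}\|X^h-A^h\|\le\sqrt8\,N_1.\tag{3}$$

**Proof Sketch.** We first swap two consecutive draws within one strike. We then add over rounds and let the extra draw be the honest party.

**Claim 3.2 (Two consecutive draws).** *If $y$ is the draw following $x_{\le\ell}$, then*
$$\mathrm E(d^{\,y}_{t,\ell}-d_{t,\ell})^2\le\mathrm E\,d_{t,\ell+1}^2-\mathrm E\,d_{t,\ell}^2 .$$

*Proof.* We drop the index $t$. The sequence $(x_{<\ell},y,x_\ell)$ has the law of $x_{\le\ell+1}$, so Claim 2.4 gives $\mathrm E(d_\ell^{\,y})^2=\mathrm E\,d_{\ell+1}^2$.

Let $m$ be the number of fresh parties after $x_{<\ell}$. Let $\bar d$ be the average of $d_\ell$ over the sign of $x_\ell$. Given $x_{\le\ell}$, the party in $y$ is uniform among the other $m-1$ parties. Therefore
$$\mathrm E_y\,Y(x_{\le\ell},y)=Y(x_{\le\ell}),\qquad
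\mathrm E_y\,Y(x_{<\ell},y)=\frac{mY(x_{<\ell})-\big(Y(x_{<\ell})+\bar d\big)}{m-1}.$$
Subtracting,
$$\mathrm E_y\,d^{\,y}_\ell=d_\ell+\frac{\bar d}{m-1}.\tag{4}$$
Hence $\mathrm E[d_\ell d_\ell^{\,y}]=\mathrm E\,d_\ell^2+\mathrm E\,\bar d^{\,2}/(m-1)\ge\mathrm E\,d_\ell^2$. Expanding the square proves the claim. ∎

When signs play no role, (4) is a fixed ratio $m/(m-1)$. It is the counterpart, for sampling without replacement, of the ratio found in [15] for Beta priors.

*Proof of Lemma 3.1.* Monotonicity follows from Claim 3.2, and $N_{\ell+1}\le\sqrt r$ holds because $|d_{t,\ell+1}|\le1$.

In Claim 3.2 we may first choose $y=(h,s)$, with $h$ uniform among the fresh parties, and then choose $x_{\le\ell}$ avoiding $h$. In every round, $R$ is a subset of the fresh parties and contains at least half of them. Summing over $t$ and over both signs gives
$$\operatorname*{avg}_{h\in R}\sum_{s=\pm}\|d_\ell^{(h,s)}-d_\ell\|_h^2\le4(N_{\ell+1}^2-N_\ell^2).$$
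Cauchy–Schwarz yields (1).

The differences $X_t^h-Y_t(\emptyset)$ and $A_t^h-Y_t(\emptyset)$ are the values of $d_{t,1}$ at $(h,-)$ and $(h,+)$. The same computation bounds the average of the sum of their squared norms by $4N_1^2$, which yields (3).

For (2), let $e(h)=\sum_t\mathrm E[d_{t,\ell}^2\mathbf 1\{h\text{ occurs in }x_{\le\ell}\}]$. Then $\|d_\ell\|_h^2\ge N_\ell^2-e(h)$ and $\sum_he(h)=\ell N_\ell^2$. So at most $2\ell\le|R|/4$ parties have $e(h)>N_\ell^2/2$. The average in (2) is thus at least $\frac34N_\ell/\sqrt2\ge N_\ell/2$. ∎

## 4 Few Rounds

When $r$ is small compared with $n$, the adversary can afford one abort in every round. The argument then needs only one draw per round and loses no logarithms.

**Theorem 4.1.** *If $n\ge1000r$, then $\beta\ge1/300$.*

*Proof.* Let $j_1,\dots,j_r$ be independent and uniform in $[n]$. Party $j_t$ aborts in round $t$ unless it has already aborted. Let $V_t=\mathrm E[O\mid\omega,j_{\le t}]$, and set $V_{r+1}=V_r=O$.

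Choose $h$ uniformly and independently. A real adversary cannot abort $h$, so it gives up if $h$ is drawn. The laws used below have density at most $3/2$ with respect to the base law, so this happens with probability at most $3r/(2n)$. We may therefore analyze the idealized attacks, which never give up, with the bias bound
$$\gamma=\hat\beta+3r/(2n).$$

*The test.* Let $U_t=\mathrm E[O\mid\omega,j_{\le t},j_{t+1}=h]$ for $0\le t<r$, and let $U_r=O$. For $t\ge1$, Claim 2.1 lets the coalition compute $U_t$ in round $t$ for every value of $j_t$. Averaging $U_t$ over $h$ gives $V_t$. Define
$$\xi_t=U_t-\mathrm E[U_t\mid\omega,h,j_{<t}],\qquad M_t=\xi_1+\dots+\xi_t .$$
Then $M$ is a martingale with $|\xi_t|\le1$, and the average of $\xi_t$ over $h$ is $V_t-V_{t-1}$. Hence
$$\mathrm E[M_r(O-\tfrac12)]=\mathrm E[(O-V_0)O]=\mathrm E(O-V_0)^2\ge\tfrac14-5\gamma .$$
The last step applies the first inequality of Claim 2.3 to $X=U_0$ and averages over $h$. Moreover,
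$$\mathrm E\,M_r^2\le\sum_t\mathrm E(U_t-V_{t-1})^2=\sum_t\mathrm E(V_{t+1}-V_{t-1})^2\le2\,\mathrm E(O-V_0)^2\le\tfrac12 .$$

*The attack.* Stop $M$ when $|M_t|$ first exceeds a threshold chosen uniformly in $[2,3]$, and call the stopped martingale $M'$. By Doob's inequality, stopping occurs with probability at most $1/8$. By Cauchy–Schwarz,
$$\big|\mathrm E[(M_r-M'_r)(O-\tfrac12)]\big|\le\tfrac12\sqrt{\tfrac12}\sqrt{\tfrac18}=\tfrac18 .$$
Since $|M'_t|\le4$, the martingale $L_t=1+M'_t/8$ lies in $[\frac12,\frac32]$. Comparing the attack of Claim 2.2 with the base strategy gives $|\mathrm E[M'_r(O-\frac12)]|\le16\gamma$.

Thus $\frac14-5\gamma\le16\gamma+\frac18$, so $\gamma\ge1/168$. Finally, $\beta\ge\frac1{168}-\frac3{2000}-\frac1{1000}>\frac1{300}$. ∎

## 5 General Case

**Theorem 5.1.** *There are constants $c,C>0$ such that, for $r\ge2$ and $C\ln^2r\le n\le r$, every $n$-party $r$-round coin-flipping protocol has*
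$$\beta\ \ge\ \frac{c}{\ln^2r}\sqrt{\frac nr}.$$

For large $C$, the hypothesis implies $n\ge16k$ and that $r$ exceeds any fixed constant. We use the model of Section 2.2 and set
$$\rho=24\sqrt K\,(\beta+2/r),\qquad b=\rho/\sqrt q .$$
Note that $\hat\beta\le\rho\le b$. Our goal is to show $b=\Omega(1/\sqrt K)$.

### 5.1 General Analysis

Fix $h$, and let $\mu_t$ be the law of the round-$t$ action under $Q_h$. A *test* is a sequence of functions $u_t(a)$ that the coalition can compute in round $t$, by the operations listed in Appendix A, such that on every run
$$\sum_t\mathrm E_{a\sim\mu_t}u_t(a)^2\le1 .$$
Write $\bar u_t=\mathrm E_{a\sim\mu_t}u_t(a)$.

**Lemma 5.2.** *Every test satisfies $\big|\sum_t\mathrm E_h[(u_t(a_t)-\bar u_t)\,O]\big|\le\rho$.*

*Proof.* Suppose first that $u\ge0$. The martingale $M_t=\sum_{s\le t}(u_s(a_s)-\bar u_s)$ has $\mathrm E_hM_r^2\le1$, and its increments are at least $-1$.

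For $\lambda,v\ge0$ we have $e^{-\lambda v}\le1-\lambda v+\lambda^2v^2/2$. It follows that
$$\exp\Big(-\lambda M_t-\frac{\lambda^2}2\sum_{s\le t}\mathrm E_{\mu_s}u_s^2\Big)$$
is a supermartingale. Taking $\lambda=\sqrt K$ gives
$$\Pr\big[\min_tM_t\le-\sqrt K\big]\le e^{-K/2}=r^{-2}.$$

Choose $\kappa$ uniformly in $[\sqrt K,\sqrt K+1]$. Stop $M$ when it first falls below $-\kappa$, and call the result $M'$. Then $L_t=1+M'_t/(2\sqrt K+4)$ is at least $\frac12$. Comparing the attack of Claim 2.2 with the base strategy gives
$$\big|\mathrm E_h[M'_r(O-\tfrac12)]\big|\le(2\sqrt K+4)\cdot2\hat\beta\le12\sqrt K\hat\beta .$$
By Cauchy–Schwarz, $|\mathrm E_h[(M_r-M_r')(O-\frac12)]|\le1/(2r)$.

For a general test, apply this to its positive and negative parts. The total is at most $24\sqrt K\hat\beta+1/r\le\rho$. ∎

### 5.2 The First Draw

Let $\nu_\ell=\mathrm E_Q N_\ell$, where the expectation includes $\omega$.

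**Lemma 5.3.** *$\nu_1\le4(\sqrt K\,b+1/r)$.*

*Proof.* Fix $1\le\ell\le k$ and $h$. For live $t$, the coalition can compute $z_t=d^{(h,-)}_{t,\ell}$ by Claim 2.4. Normalize it by its running norm:
$$S_t=r^{-2}+\sum_{s\le t}\mathrm E_x z_s^2,\qquad\psi_t=z_t/\sqrt{S_t}.$$
Here $\mathrm E_x$ is over draws that avoid $h$, and $z_t=0$ in rounds that are not live. On every run,
$$\|\psi\|_h^2=\sum_t\frac{S_t-S_{t-1}}{S_t}\le\ln(1+r^3)\le K,$$
$$\langle\psi,z\rangle_h=\sum_t\frac{S_t-S_{t-1}}{\sqrt{S_t}}\ge\frac{S_r-r^{-2}}{\sqrt{S_r}}\ge\|z\|_h-\frac1r .$$

*An upper bound from fairness.* Let $u_t(a)=\psi_t(x_{\le\ell})/\sqrt{qK}$ if $a$ is a strike beginning with $x_{\le\ell}$, and let $u_t(a)=0$ if $a$ is empty. This is a test. Since $\psi_t$ has mean zero given $x_{<\ell}$, we have $\bar u_t=0$. For the same reason, item 2 of Claim 2.4 gives
$$\sum_t\mathrm E_h[u_t(a_t)O]=\sqrt{q/K}\;\mathrm E_h\langle\psi,d_\ell^{(h,+)}\rangle_h .$$
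By Lemma 5.2, $\mathrm E_h\langle\psi,d_\ell^{(h,+)}\rangle_h\le\sqrt K\,b$.

*A lower bound from the swap.* By Cauchy–Schwarz and the triangle inequality,
$$\langle\psi,d^{(h,+)}_\ell\rangle_h\ge\|d_\ell\|_h-\frac1r-(1+\sqrt K)\Big(\|d_\ell^{(h,-)}-d_\ell\|_h+\|d_\ell^{(h,+)}-d_\ell\|_h\Big).$$
Average over $h$ using (★), and apply (1) and (2). We obtain
$$\frac{\nu_\ell}2\le\sqrt K\,b+\frac1r+6\sqrt K\;\mathrm E_Q\sqrt{N_{\ell+1}^2-N_\ell^2}.\tag{5}$$

*Choosing the draw.* We may assume $\nu_1>1/r$. Put $\varepsilon=1/(48^2K)$. Then $(1+\varepsilon)^k\ge e^{k\varepsilon/2}\ge r^2$, while $\nu_{k+1}\le\sqrt r$. Hence some $\ell\le k$ has $\nu_{\ell+1}\le(1+\varepsilon)\nu_\ell$. For this $\ell$, Cauchy–Schwarz gives
$$\mathrm E_Q\sqrt{N_{\ell+1}^2-N_\ell^2}\le\sqrt{(\nu_{\ell+1}-\nu_\ell)(\nu_{\ell+1}+\nu_\ell)}\le2\sqrt\varepsilon\,\nu_\ell .$$
The last term of (5) is then at most $\nu_\ell/4$. So $\nu_\ell\le4(\sqrt K\,b+1/r)$, and $\nu_1\le\nu_\ell$ by Lemma 3.1. ∎

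Let $\eta_h=\mathrm E_h\|X^h-A^h\|$. By (★), (3) and Lemma 5.3,
$$\operatorname*{avg}_{h\in[n]}\eta_h\le12(\sqrt K\,b+1/r).\tag{6}$$

### 5.3 Looking Ahead

*Proof of Theorem 5.1.* Fix $h$, work under $Q_h$, and drop the superscript $h$.

*The sequence $X$ forecasts the outcome.* Let $\phi_t$ be numbers that the coalition can compute before choosing $a_t$. Suppose they vanish outside live rounds and always satisfy $\sum_t\phi_t^2\le3$. Then
$$u_t(a)=\phi_t\,\mathbf 1\{a\text{ is a strike}\}/\sqrt{3q}$$
is a test. By Claim 2.4,
$$\mathrm E_h[(u_t(a_t)-\bar u_t)O]=\sqrt{q/3}\;\mathrm E_h[\phi_t(A_t-O)].$$
Apply Lemma 5.2, and replace $A$ by $X$ using Cauchy–Schwarz. This gives
$$\Big|\mathrm E_h\sum_t\phi_t(O-X_t)\Big|\le\sqrt3\,(b+\eta_h).\tag{7}$$

*The coalition sees the forecast early.* Set $X_{r+1}=O$ and $\Delta_t=X_{t+1}-X_t$. By Claims 2.1 and 2.4, the coalition can compute $\Delta_t$ in round $t$ as a function of $a_t$. Let $\bar\Delta_t$ be its mean under $\mu_t$.

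Choose $\zeta$ uniformly in $[1,2]$. Let $\tau$ be the first round $t$ at which one of the following holds, with $\tau=r+1$ if there is none:

- at least $T-1$ strikes precede round $t$;
- $\sum_{s<t}\Delta_s^2>\zeta$;
- $\sum_{s<t}\mathrm E_{\mu_s}\Delta_s^2>\zeta$.

The event $\{t<\tau\}$ is known before $a_t$ is chosen. On this event, round $t$ is live, and so is round $t+1$ if $t<r$. Both $\sum_{t<\tau}\Delta_t^2$ and $\sum_{t<\tau}\mathrm E_{\mu_t}\Delta_t^2$ are at most $3$. Define
$$I_1=\mathrm E_h\sum_{t<\tau}\Delta_t(O-X_t),\qquad I_2=\mathrm E_h\sum_{t<\tau}\Delta_t(O-X_{t+1}).$$

In $I_2$ the term $t=r$ vanishes. So (7), with $\phi_{t+1}=\Delta_t\mathbf 1\{t<\tau\}$, gives $|I_2|\le\sqrt3(b+\eta_h)$.

In $I_1$, write $\Delta_t=\bar\Delta_t+(\Delta_t-\bar\Delta_t)$. By (7), the first part contributes at most $\sqrt3(b+\eta_h)$ in absolute value. The second part is uncorrelated with $X_t\mathbf 1\{t<\tau\}$. Lemma 5.2, with $u_t=\Delta_t\mathbf 1\{t<\tau\}/\sqrt3$, bounds its contribution by $\sqrt3\rho$. Altogether,
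$$|I_1|+|I_2|\le6(b+\eta_h).\tag{8}$$

*The forecast must move.* Expanding and telescoping,
$$I_1-I_2=\mathrm E_h\sum_{t<\tau}\Delta_t^2=\mathrm E_h\sum_{t<\tau}\mathrm E_{\mu_t}\Delta_t^2,$$
$$I_1+I_2=\mathrm E_h(O-X_1)^2-\mathrm E_h(O-X_\tau)^2 .$$
The expected number of strikes is at most $qr=(T-1)/16$. Markov's inequality, applied to each of the three stopping conditions, gives
$$\Pr[\tau\le r]\le\tfrac1{16}+2(I_1-I_2).$$
Since $X_{r+1}=O$, we have $\mathrm E_h(O-X_\tau)^2\le\Pr[\tau\le r]$. With (8),
$$\mathrm E_h(O-X_1)^2\le\tfrac1{16}+18(b+\eta_h).$$

On the other hand, $X_1$ depends only on the corrupted tapes, because $h$ sends nothing in the schedules that define it. By Claim 2.3, the left side is at least $\frac14-5\hat\beta$. Averaging over $h$ and using (6),
$$\tfrac3{16}\le5\hat\beta+18b+216(\sqrt K\,b+1/r)\le240\sqrt K\,b+216/r .$$
For large $r$ this gives $\sqrt K\,b\ge1/1920$, that is,
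$$\beta+\frac2r\ \ge\ \frac{\sqrt q}{46080\,K}\ \ge\ \frac1{46080\,K}\sqrt{\frac n{128\,kr}}.$$
Here $K=O(\ln r)$ and $k=O(\ln^2r)$. Because $n\ge16k$, the right side is $\Omega(1/(\sqrt r\ln r))$, which exceeds $4/r$ for large $r$. The theorem follows. ∎

### 5.4 More Honest Parties

**Corollary 5.4.** *Suppose the adversary may corrupt at most $n-s$ parties, and let $n'=\lfloor n/s\rfloor$. If $r\ge2$ and $C\ln^2r\le n'\le r$, it can achieve bias $c\sqrt{n'/r}/\ln^2r$. If $n'\ge1000r$, it can achieve bias $1/300$.*

*Proof.* Partition the parties into $n'$ groups of size at least $s$, and regard each group as one party. Apply Theorem 5.1 or Theorem 4.1. The attack leaves one group uncorrupted. ∎

## 6 Conclusion and Discussion

With a single honest party, the bias of coin flipping must grow polynomially with the number of parties. We proved this in two regimes.

- **Few rounds.** Fewer than $n/1000$ rounds force a constant bias.
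- **General.** For $C\log^2r\le n\le r$, the bias is $\tilde\Omega(\sqrt{n/r})$.

The exact exponent of $n$ is not determined here. Our attack changes the law of each of its $T$ strikes only slightly, which is why it gains a factor $\sqrt T$ rather than $T$. A stronger bound would need to control executions that are far from the base law.

It would also be interesting to remove the factor $\log^2r$. Another direction is to apply Lemma 3.1 to fair computation with inputs, since its proof uses nothing about the outcome except that it is bounded.

## A Efficient Implementation

**Claim A.1.** *Every attack above can be implemented efficiently within statistical distance $1/(nr)$.*

*Proof.* Below, "polynomial" means polynomial in $n$ and $r$. An attack is specified by $h$, the index $\ell$, and which test and sign it uses. This is $O(\log nr)$ bits of advice.

*Estimating the numbers.* Apart from stopping indicators, every number an attack uses is built from outcomes available through Claim 2.1. The construction has a constant number of layers, each using these operations:

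- averaging over random draws or actions;
- adding at most $r$ terms, or multiplying two terms;
- taking a positive or negative part;
- dividing by a quantity that is at least inverse polynomial, or by its square root.

The denominators are $q$, $K$, $S_t\ge r^{-2}$, $L_t\ge\frac12$, and fixed constants. All intermediate values are polynomially bounded.

Suppose the earlier stopping indicators have been computed correctly. Replace each average by an empirical average. By Hoeffding's inequality and induction over the layers, polynomially many samples estimate every required number within any prescribed inverse polynomial $\delta$. The total failure probability can be made exponentially small in $nr$.

*Stopping.* The number of strikes is known exactly. Every other stopping indicator compares one of these numbers with a threshold that is uniform on an interval of length $1$. Under the base law, the unstopped number is independent of its threshold, so the two are within $\delta$ of each other with probability at most $2\delta$.

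There are at most $3r$ comparisons, and the law of the attack has polynomially bounded density with respect to the base law. So some comparison is decided incorrectly with probability at most $\delta\cdot\mathrm{poly}(n,r)$.

*Sampling the actions.* The weights $L_t(a)$ lie between $\frac12$ and a polynomial. Rejection sampling from $\mu_t$ with the estimated weights therefore takes polynomial time and has error $\delta\cdot\mathrm{poly}(n,r)$ per round. The choice with probability $X$ in Claim 2.3 needs just one simulated execution.

Taking $\delta$ to be a sufficiently small inverse polynomial makes the total error at most $1/(nr)$. ∎
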